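\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\sys}{\mathrm{sys}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Dilatations in kernels of quantum representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the least dilatation of a pseudo-Anosov class in the kernel of the level $r$ quantum $SU(2)$ or $SO(3)$ representation of the mapping class group of a closed surface is comparable to $r^2$, with constants independent of the genus. This gives the optimal rate in the asymptotic faithfulness theorem and answers a question of Costantino and Martelli. We also show that kernel elements of dilatation below $(r/220)^2$ are multi-twists, up to the hyperelliptic involution in genus two. This confirms the description of the kernel proposed by Masbaum in that range. The proofs combine leading terms of curve operators with a systolic counting argument.
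\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quantum representations}

Let $F$ be a closed, connected, oriented surface of genus $g\geq 2$ and let $\Mod(F)$ be its mapping class group. By a {\em curve} we mean an essential simple closed curve, usually taken up to isotopy. We write $T_\gamma$ for the Dehn twist along $\gamma$ and $i(\cdot,\cdot)$ for the geometric intersection number. For $g=2$, the hyperelliptic involution is denoted by $\iota$.

Fix an integer $p\geq 3$, a field $K$, and a primitive $2p$-th root of unity $A\in K$. The skein theoretic TQFT of \cite{BHMV} provides a finite dimensional vector space $V$ and a projective representation
$$\rho:\Mod(F)\to PGL(V).$$
(It is defined over $K$, or over a finite extension by which we then replace $K$. The usual choice is $K=\mathbb C$.) This is the Witten-Reshetikhin-Turaev $SU(2)$ representation for $p$ even, and the $SO(3)$ representation for $p$ odd. We call the multiplicative order $r$ of $A^4$ its {\em level}. Thus $r=p/2$ for $p$ even and $r=p$ for $p$ odd.

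The kernel of $\rho$ contains $T_\gamma^{2p}$ for every $\gamma$, and it contains $T_\gamma^p$ if $p$ is odd. For $g=2$ it also contains $\iota$. On the other hand, the {\em asymptotic faithfulness} theorem of Andersen \cite{An} and of Freedman, Walker and Wang \cite{FWW} says that a given non-central class lies in the kernel for finitely many levels only, cf. also \cite{MN}. We determine how large the level has to be in terms of the dynamics of that class.

The {\em dilatation} of $\phi\in\Mod(F)$ is
$$\lambda(\phi)=\sup_\gamma\ \limsup_{n\to\infty}\ \ell_X(\phi^n\gamma)^{1/n},$$
where $\gamma$ runs over all curves and $\ell_X$ is the length in any hyperbolic metric $X$. It is the usual dilatation if $\phi$ is pseudo-Anosov. In general it exceeds $1$ exactly when $\phi$ has a pseudo-Anosov piece, and $\lambda(\phi^n)=\lambda(\phi)^n$ for $n>0$.

\begin{theorem}\label{main}
For every $g\geq 2$, each pseudo-Anosov element $\phi$ of $\ker\rho$ satisfies
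$$\lambda(\phi)\geq (r/220)^2,$$
and $\ker\rho$ contains a pseudo-Anosov element with $\lambda(\phi)\leq 65\,r^2$.
\end{theorem}

Hence a pseudo-Anosov class of dilatation $\lambda$ is detected at all levels $r>220\sqrt\lambda$, and the exponent $1/2$ cannot be lowered in any genus. We have not tried to optimize the constants.

The closest earlier result is due to Costantino and Martelli \cite{CM}. For a {\em punctured} surface of Euler characteristic $\chi$, and for their version of the quantum representations, they prove detection at all levels
$$r>-6\chi\,(\lambda^{-9\chi}-9\chi-1)+1.$$
Their argument needs the punctures, and they leave open whether a bound of this kind exists for closed surfaces. Theorem \ref{main} provides one, of the optimal order and free of $\chi$.

Theorem \ref{main} has a classical analogue in genus one: hyperbolic matrices in the principal congruence subgroup of level $N$ of $SL(2,\mathbb Z)$ have $|\tr|\geq N^2-2$, cf. \cite{BS}. In higher genus, lower bounds for dilatations which do not depend on $g$ are known for the terms of the Johnson filtration, \cite{FLM,MP}.

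Our second result describes all elements of the kernel below the threshold of Theorem \ref{main}.

\begin{theorem}\label{main-twist}
Let $\phi\in\ker\rho$ and $\lambda(\phi)<(r/220)^2$. Then $\phi$ (or possibly $\iota\phi$, if $g=2$) is a product $\prod T_\gamma^{n_\gamma}$ over disjoint, non-isotopic curves, with $r\mid 2n_\gamma$ for all $\gamma$. In particular, for $p$ odd it is a product of $p$-th powers of commuting Dehn twists.
\end{theorem}

Masbaum \cite{Ma} asked whether $\ker\rho$ is generated by the $p$-th powers of Dehn twists when $p\geq 5$ is prime and $g\geq 3$, cf. \cite[Question 1.1]{DS}. Detcherry and Santharoubane \cite{DS} proved that it lies in the group generated by these powers and by separating twists. For $g\geq 6$ and large $p$ they replaced the separating twists by the commutator subgroup of the Johnson kernel. Theorem \ref{main-twist} gives a positive answer for the classes of dilatation below $(p/220)^2$, for all odd $p$. We do not settle the question for classes of larger dilatation.

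\subsection{Applications}

Applying Theorem \ref{main-twist} to the powers of $\phi$ we obtain

\begin{corollary}
If $\phi$ has a pseudo-Anosov piece then the order of $\rho(\phi)$ is at least $2\log(r/220)/\log\lambda(\phi)$.
\end{corollary}

The conjecture of Andersen, Masbaum and Ueno \cite{AMU} predicts that this order is infinite for large $r$. That much stronger statement is known in special cases, see \cite{De} for a recent one, and it does not follow from our results.

The next corollary makes no reference to quantum topology.

\begin{corollary}\label{powers}
For every $g\geq 2$ and $N\geq 1$, the least dilatation of a pseudo-Anosov class in the subgroup generated by the $N$-th powers of all Dehn twists lies between $(N/880)^2$ and $4N^2+2$.
\end{corollary}

\begin{proof}
The lower bound is trivial for $N\leq 880$. Otherwise take $p=N$ for $N$ odd and $p=N/2$ for $N$ even. Then the subgroup lies in $\ker\rho$ and $r\geq N/4$, so Theorem \ref{main} applies. The upper bound is (\ref{e-thurston}) below.
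\end{proof}

Finally, $K$ may be a finite field, in which case $\ker\rho$ has finite index. Since $\log\lambda(\phi)$ is the Teichm\"uller translation length of $\phi$, we have

\begin{corollary}
For $K$ finite, the shortest closed Teichm\"uller geodesic in the finite cover of the moduli space defined by $\ker\rho$ has length between $2\log r-11$ and $2\log r+5$, in every genus $g\geq 2$.
\end{corollary}

\subsection{Curve operators}

Every curve $\gamma$ defines a {\em curve operator} $Z(\gamma)\in \mathrm{End}(V)$, and $\rho(\phi)Z(\gamma)\rho(\phi)^{-1}=Z(\phi\gamma)$. Consequently,
\begin{equation}\label{e-kernel}
Z(\phi\gamma)=Z(\gamma)\quad\text{for all}\ \phi\in\ker\rho\ \text{and all}\ \gamma.
\end{equation}
As in \cite{FWW}, we study the kernel by asking when two curves can have the same operator. From now on let
$$m=\lfloor (r-2)/12\rfloor.$$

\begin{theorem}\label{detect}
Let $\alpha,\beta,\delta$ be curves with $Z(\alpha)=Z(\beta)$. If $i(\beta,\delta)\leq m$ then $i(\alpha,\delta)\geq i(\beta,\delta)$.
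\end{theorem}

The proof, in Sections \ref{s-graphs}--\ref{s-detect}, computes the leading term of $Z(\beta)^2$ with respect to a pants decomposition containing $\delta$. Such leading terms were used in \cite{FWW}, and their non-vanishing in the limit of large $r$ plays a role in \cite{ChM,DK}. What we need is a range of validity which is linear in $r$ and independent of $F$. Arcs which return to the same boundary component of a pair of pants are the source of difficulty. We deal with them by first raising all intersection numbers with the pants curves by the same large amount, a technique of Przytycki and Sikora \cite[Sec. 6]{PS}.

Farb, Leininger and Margalit \cite{FLM} bound dilatations by comparing a shortest curve with its image. Combined with Theorem \ref{detect}, their method yields a bound linear in $r$. The quadratic bound comes from the following metric statement.

Let $Y$ be either $F$ or a component, other than a pair of pants, of the complement of a family of disjoint non-isotopic curves. Give $Y$ a Riemannian metric, which may be undefined at finitely many points. For a non-peripheral curve $\gamma$ in $Y$ let $\ell(\gamma)$ be the infimum of the lengths of its embedded representatives in $Y$ which avoid these points. Let $\sys(Y)$ be the infimum of $\ell(\gamma)$ over all such $\gamma$.

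\begin{theorem}\label{short}
If $\alpha,\beta$ are non-isotopic, non-peripheral curves in $Y$ and $Z(\alpha)=Z(\beta)$, then
$$\ell(\alpha)+\ell(\beta)\geq \frac r{110}\,\sys(Y).$$
\end{theorem}

It is proved in Section \ref{s-short}. Theorem \ref{main} is deduced from it below, and Theorem \ref{main-twist} in Section \ref{s-twist}.

\subsection{Proof of Theorem \ref{main}}

We regard $Y$ as a surface with punctures. The lower bound is the case $Y=F$ of

\begin{proposition}\label{piece}
Let $\phi\in\ker\rho$ preserve $Y$ and fix no non-peripheral curve in $Y$. Assume that $\phi|_Y$ is pseudo-Anosov with dilatation $\theta$, or that it is periodic, in which case we put $\theta=1$. Then $\theta\geq (r/220)^2$.
\end{proposition}

\begin{proof}
Let $\tau=\log\theta$. There are metrics $g_t$, $t\in\mathbb R$, on $Y$ such that $\phi|_Y$ is represented by an isometry from $g_t$ to $g_{t+\tau}$, and such that lengths in $g_t$ and in $g_{t'}$ differ by a factor of at most $e^{|t-t'|}$. In the pseudo-Anosov case take the singular flat metrics $e^{2t}dx^2+e^{-2t}dy^2$ given by the invariant foliations. In the periodic case take one invariant hyperbolic metric with cusps for all $t$. The systole $s_t$ of $g_t$ is positive, because a very short curve is contractible or peripheral. It is continuous and periodic in $t$, so we can assume that it attains its minimum at $t=0$.

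Given $\ve>0$, choose a non-peripheral $\alpha$ of $g_0$-length at most $(1+\ve)s_0$. Then $\phi\alpha$ has $g_\tau$-length at most $(1+\ve)s_0$. Hence, in the metric $g_{\tau/2}$, both curves have length at most $(1+\ve)\sqrt\theta\, s_0$, while the systole is at least $s_0$. The two curves are distinct and, by (\ref{e-kernel}), they have the same operator. By Theorem \ref{short}, $2(1+\ve)\sqrt\theta\geq r/110$.
\end{proof}

For the upper bound take a chain of $2g$ curves, in which consecutive curves meet once and all other pairs are disjoint. It fills $F$. Let $T_o$ and $T_e$ be the products of the twists along its odd and its even numbered curves. By Thurston's construction, \cite{Th}, \cite[Ch. 14]{FM}, $T_o^NT_e^{-N}$ is pseudo-Anosov with $\lambda+\lambda^{-1}=2+\mu N^2$. Here $\mu$ is the largest eigenvalue of $JJ^t$, where $J$ is the matrix of intersection numbers between the two families. Rows and columns of $J$ have sums at most $2$, so $\mu\leq 4$ and
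\begin{equation}\label{e-thurston}
\lambda(T_o^NT_e^{-N})<4N^2+2.
\end{equation}
For $N=2p\leq 4r$ this class lies in $\ker\rho$, and $4N^2+2\leq 65r^2$. \qed

\section{Colored graphs in handlebodies}\label{s-graphs}

We recall the facts about $V$ which we use. For the skein calculus see \cite{KL,MV}. Put
$$e(a)=-A^{2a+2}-A^{-2a-2}.$$
For $0\leq a\leq r-2$ let $f_a$ be the Jones-Wenzl idempotent on $a$ strands. It is the identity plus a combination of diagrams with {\em turnbacks}, that is, with crossingless arcs joining adjacent endpoints on the same side. It has the following properties.

\begin{itemize}
\item[(F1)] $f_a$ is killed by turnbacks. Hence a crossing of two of its strands multiplies it by $A^{\pm1}$. A kink in one strand multiplies it by $-A^{\pm 3}$, and a circle around all strands multiplies it by $e(a)$.
\item[(F2)] The identity on $a$ strands is the sum of $f_a$ and of terms each of which factors through some $f_b$ with $b<a$ and $b\equiv a$ mod $2$.
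\end{itemize}

Let $B$ be a ball with disjoint discs $D_1,D_2,D_3$ in its boundary, carrying $a$, $b$ and $c$ points respectively. Draw $B$ as a thickened planar disc. There is at most one crossingless tangle with these endpoints which has no closed components and no turnback at any $D_j$. It exists if and only if $a+b+c$ is even and $a,b,c$ satisfy the triangle inequalities, and then we denote it by $\Upsilon(a,b,c)$. It has $(b+c-a)/2$ strands between $D_2$ and $D_3$. For any tangle $T$ with these endpoints, let $\la T\ra\in K$ be the coefficient of $\Upsilon(a,b,c)$ in its expansion into crossingless tangles, and let $\la T\ra=0$ if $\Upsilon(a,b,c)$ does not exist. By (F1),

\begin{itemize}
\item[(F3)] once $f_a,f_b,f_c$ are attached at the three discs, $T$ equals $\la T\ra\,\Upsilon(a,b,c)$.
\end{itemize}

Let $P=\{\gamma_1,\dots,\gamma_{3g-3}\}$ be a pants decomposition of $F$, and let $H$ be a handlebody bounded by $F$ in which the $\gamma_j$ bound disjoint discs. These discs cut $H$ into balls as above. An {\em even coloring} $c$ assigns an even number $c_j\geq 0$ to each $\gamma_j$, so that the three numbers around every pair of pants satisfy the triangle inequalities and have sum at most $2r-4$. It defines a skein $u_c$ in $H$, made of $f_{c_j}$ at the $j$-th disc and of a tangle $\Upsilon$ in each ball. By \cite{BHMV}, cf. also \cite[Sec. 2]{FWW},

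\begin{itemize}
\item[(F4)] $V$ is a quotient of the Kauffman bracket skein module of $H$. The operator $Z(\gamma)$ adds to a skein a copy of $\gamma$ pushed slightly into $H$. If $\phi$ extends over $H$, then $\rho(\phi)$ is induced by that extension, up to a scalar.
\item[(F5)] The vectors $u_c\in V$, for even colorings $c$, are linearly independent.
\end{itemize}

(They form a basis for $p$ odd, and a part of one for $p$ even. Using even colors only lets us treat both cases together.) By (F1), $Z(\gamma_j)u_c=e(c_j)u_c$.

We will also need pants decompositions adapted to a pair of curves.

\begin{lemma}\label{pants}
If $i(\beta,\delta)=n>0$, then $\delta$ belongs to a pants decomposition $P$ with $i(\beta,\gamma)\leq 2n$ for all $\gamma\in P$.
\end{lemma}

\begin{proof}
Put $\beta$ in minimal position with $\delta$ and cut $F$ along $\delta$. It is enough to prove the following claim. If $S$ is a compact, connected, oriented surface with $\chi(S)<0$ and $E\subset S$ is a union of disjoint proper arcs with at most $2n$ endpoints in total, then $S$ has a pants decomposition each curve of which can be drawn so that it meets $E$ at most $2n$ times.

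We use induction on $-\chi(S)$. Boundary parallel arcs lie in a collar of $\p S$ and can be discarded. If no arc remains, or if $S$ is a pair of pants, there is nothing to prove. Otherwise choose an arc, and let $N$ be a regular neighborhood of the union of that arc and of the boundary components which it touches. Then $N$ is a pair of pants whose frontier consists of non-contractible circles. The frontier meets $E$ once for every endpoint of another arc on those boundary components. Hence the part of $E$ outside $N$ is a union of arcs with at most $2n$ endpoints in total, those on the frontier included. Each component of the closure of $S-N$ is either an annulus or a surface to which the inductive hypothesis applies. The curves obtained in these components, together with the frontier of $N$, give the required decomposition after repeated and boundary parallel curves are removed.
\end{proof}

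\section{Arcs in pairs of pants}\label{s-arcs}

For $x,x'\in K$ we write $x\doteq x'$ if $x=\pm A^jx'$ for some $j\in\mathbb Z$. By (F1), composing a tangle $T$ in $B$ with a framed braid at one of the discs does not change $\la T\ra$ up to $\doteq$.

The complement of $D_1\cup D_2\cup D_3$ in $\p B$ is a pair of pants. Given an essential simple arc $\sigma$ in it, let $T\cup\sigma$ be the tangle obtained by pushing $\sigma$ slightly into $B$, so that it stays between $T$ and $\p B$ and ends on the discs.

\begin{lemma}\label{arc}
Let $T$ have $a,b,c$ endpoints on $D_1,D_2,D_3$, where $a,b,c\leq r-2$ and $\Upsilon(a,b,c)$ exists.\\
(1) If $\sigma$ joins two different discs then $\la T\cup\sigma\ra\doteq\la T\ra$.\\
(2) If $\sigma$ joins $D_1$ to itself and $y=(b+c-a)/2\geq 1$, then
$$\la T\cup\sigma\ra\doteq (A^{2y}-A^{-2y})\,\la T\ra.$$
\end{lemma}

\begin{proof}
Sliding an endpoint of $\sigma$ along the boundary of a disc, or changing the framing of $\sigma$, composes $T\cup\sigma$ with a framed braid at a disc. So we can assume that the endpoints of $T$ remain consecutive on each disc. Then every turnback in the expansion of $T$ is a turnback of $T\cup\sigma$, and it is enough to consider $T=\Upsilon(a,b,c)$. Up to isotopy and sliding, $\sigma$ is determined by the discs on which it ends.

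In case (1) we can draw $\sigma$ parallel to the strands of $T$ between the two discs. The result is again a tangle $\Upsilon$.

In case (2), $\sigma$ separates $D_2$ from $D_3$. We can draw it as a lasso which leaves $D_1$ between the strands going to $D_2$ and those going to $D_3$, passes over the $y$ strands joining $D_2$ to $D_3$, and returns under them. Inserting $f_y$ at both ends of these $y$ strands does not change $\la T\cup\sigma\ra$. Therefore we consider $y$ horizontal strands with $f_y$ at both ends, and two more endpoints below them. Let $W_j$ be this tangle with a lasso, based at the two lower endpoints, around the lowest $j$ strands. Let $W'$ be the crossingless tangle in which the lowest strand is cut and its two halves are led to the lower endpoints.

The tip of the lasso in $W_j$ forms a clasp with the $j$-th strand. Resolving its two crossings gives
$$W_j=A^{2\epsilon}\,W_{j-1}+(1-A^{-4\epsilon})\,W'_j,$$
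where $\epsilon=\pm1$ is the handedness of the clasp, which does not depend on $j$. In $W'_j$ the $j$-th strand is cut and its halves are led down across the strands below it. Thus $W'_j$ differs from $W'$ by braids at the left and at the right end, and it is a multiple of $W'$ by (F1). Consequently,
$$W_y=A^{2\epsilon y}\,W_0+\kappa\, W'$$
for some $\kappa\in K$. To find $\kappa$, join the two lower endpoints. This turns $W_y$, $W_0$ and $W'$ into $e(y)f_y$, $e(0)f_y$ and $f_y$. Hence
$$\kappa=e(y)-A^{2\epsilon y}e(0)=\epsilon A^{-2\epsilon}(A^{2y}-A^{-2y}).$$
Inside $B$, the tangle $W_0$ has a turnback at $D_1$, while $W'$ becomes $\Upsilon(a+2,b,c)$. The statement follows.
\end{proof}

\section{Proof of Theorem \ref{detect}}\label{s-detect}

Let $P$ and $H$ be as in Section \ref{s-graphs}. For a union $C$ of disjoint curves, $Z(C)$ denotes the product of the operators of its components.

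\begin{proposition}\label{leading}
Let $k$ be an even number with $0<3k\leq r-2$, and let $u$ be the vector $u_c$ with all colors equal to $k$. Assume that the numbers $n_j=i(C,\gamma_j)$ are even and at most $k$, and that every component of $C$ intersects some $\gamma_j$ essentially. Then $d=(k+n_j)_j$ is an even coloring and
$$Z(C)u=\kappa\, u_d+\sum_c \kappa_c\, u_c,\qquad \kappa\neq 0,$$
where the sum is over even colorings $c\neq d$ with $c_j\leq d_j$ for all $j$.
\end{proposition}

\begin{proof}
All $d_j$ lie between $k$ and $2k$, and $6k\leq 2r-4$, so $d$ is an even coloring. Put $C$ in minimal position with $P$. Then $Z(C)u$ is represented by a skein meeting the $j$-th disc in $d_j$ points. Apply (F2) at every disc and then (F3) in every ball. This gives an expansion of the stated form, in which, up to $\doteq$, the coefficient $\kappa$ is the product over all balls of the numbers
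$$\la \Upsilon(k,k,k)\cup\sigma_1\cup\dots\cup\sigma_l\ra.$$
Here $\sigma_1,\dots,\sigma_l$ are the arcs of $C$ in the corresponding pair of pants. They are essential and disjoint, so they can be pushed to different depths and added one at a time by Lemma \ref{arc}.

If no arc has both ends on the same disc, the above number is $\doteq 1$. Otherwise suppose that an arc joins $D_1$ to itself. It separates $D_2$ from $D_3$, so every arc has at least one end on $D_1$. The quantity $y=(b+c-a)/2$ is initially $k/2$. It is not changed by an arc from $D_1$ to another disc, and it drops by one with each arc from $D_1$ to itself. There are at most $k/2$ arcs of the latter kind. So $1\leq y\leq k/2<r$ whenever Lemma \ref{arc}(2) is applied, and none of the factors $A^{2y}-A^{-2y}$ vanishes.
\end{proof}

Now let $Z(\alpha)=Z(\beta)$ and $n=i(\beta,\delta)\leq m$, and suppose that $i(\alpha,\delta)<n$. Take $P$ from Lemma \ref{pants}, let $C$ consist of two parallel copies of $\beta$, and let $k=4n$. Since $12n\leq r-2$, Proposition \ref{leading} applies. Hence $Z(\beta)^2u$ is a combination of vectors $u_c$, and one of those appearing with a non-zero coefficient has color $k+2n=6n$ on $\delta$.

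On the other hand, $Z(\alpha)^2u$ is represented by a skein which meets the disc bounded by $\delta$ in $k+2\,i(\alpha,\delta)\leq 6n-2$ points. By (F2) and (F1), it is killed by the operator
$$\Pi=\prod_{a=0,2,\dots,6n-2}\big(Z(\delta)-e(a)\big).$$
For $a$ in this range, the equality $e(a)=e(6n)$ would imply that $(A^4)^{3n-a/2}=1$ or $(A^4)^{3n+a/2+1}=1$. Both exponents lie strictly between $0$ and $r$, so this is impossible. All $u_c$ are eigenvectors of $\Pi$, and those of color $6n$ on $\delta$ have a non-zero eigenvalue. By (F5), $\Pi\, Z(\beta)^2u\neq 0$. This contradicts $Z(\alpha)=Z(\beta)$. \qed

\begin{corollary}\label{gap}
Let $m\geq 2$. If $\alpha,\beta$ are non-isotopic curves with $Z(\alpha)=Z(\beta)$, then $i(\alpha,\beta)>m$.
\end{corollary}

\begin{proof}
If $0<i(\alpha,\beta)\leq m$, then Theorem \ref{detect} fails for $\delta=\alpha$. If $i(\alpha,\beta)=0$, then $\beta$ is a non-peripheral curve in a component of $F-\alpha$. That component contains a curve $\delta$ with $i(\beta,\delta)\in\{1,2\}$, and Theorem \ref{detect} fails for this $\delta$.
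\end{proof}

\section{Proof of Theorem \ref{short}}\label{s-short}

We first extend Theorem \ref{detect} to non-simple $\delta$. A {\em loop} is a closed curve immersed in general position. A {\em smoothing} of a loop is an embedded $1$-manifold obtained by resolving each double point in one of the two possible ways. The following fact is known, cf. \cite{MS,DT}. We include a short proof.

\begin{lemma}\label{smooth}
For every curve $\alpha$, every loop $\delta$ has a smoothing $C$ with $i(C,\alpha)\geq i(\delta,\alpha)$.
\end{lemma}

\begin{proof}
Lift the holonomy of a hyperbolic metric $X$ to $SL(2,\mathbb R)$. By the identity $\tr(UW)+\tr(UW^{-1})=\tr\,U\ \tr\,W$, the trace of $\delta$ is a signed sum, over all smoothings $C$, of the products of the traces of the components of $C$. Therefore
$$\ell_X(\delta)\leq\max_C\,\ell_X(C)+\mathrm{const},$$
with a constant independent of $X$. Apply this to the metrics $T_\alpha^nX$ and divide by $n$. The statement follows, since $\ell_{T_\alpha^nX}(\gamma)/n$ tends to $i(\gamma,\alpha)\,\ell_X(\alpha)$ for every loop $\gamma$.
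\end{proof}

Let $\alpha,\beta$ be as in Theorem \ref{short} and let $s=\sys(Y)$. We can assume that $s>0$. We can also assume that $r>220$, because $\ell(\alpha)+\ell(\beta)\geq 2s$.

Choose transverse embedded representatives of $\alpha$ and $\beta$ in $Y$ whose total length $\Lambda$ is close to $\ell(\alpha)+\ell(\beta)$. If they bound a bigon, exchange the two sides of an innermost one and round the corners. Both curves remain embedded and keep their isotopy classes, two crossings disappear, and the total length changes arbitrarily little. So we can assume that $\alpha$ and $\beta$ are in minimal position. They cross at $n=i(\alpha,\beta)$ points and, by Corollary \ref{gap},
$$n\geq M,\quad\text{where}\ M=m+1.$$

Orient $\alpha$ and $\beta$, and let $Q$ be the set of crossings of the more frequent sign, so that $|Q|\geq n/2$. A {\em circuit} is a pair of arcs $a\subset\alpha$ and $b\subset\beta$, each of which joins the same two distinct points of $Q$. The arcs may cross each other. We denote by $|a|$ and $|b|$ the numbers of edges of the graph $\alpha\cup\beta$ which they contain.

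\begin{lemma}\label{circuit}
(1) The total length of every circuit is at least $s$.\\
(2) If $|a|\leq m$ and $|b|\leq m$, then $|a|=|b|$.
\end{lemma}

\begin{proof}
Consider the closed path which runs along $a$ and returns along $b$. Since the two endpoints have the same sign, this path arrives at $a$ from one side of $\alpha$ and leaves $a$ to the other side. The same holds for $b$ and $\beta$. Round the two corners, and push the path off $a$ and $b$ so that it crosses $\alpha$ once along $a$ and crosses $\beta$ once along $b$. The resulting loop $\delta$ meets $\alpha$ in $|b|$ points and $\beta$ in $|a|$ points.

In the universal cover of $F$, a lift of $\beta$ meets each lift of $\alpha$ at most once. Hence two consecutive crossings of a lift of $\delta$ with the lifts of $\alpha$ lie on different lifts of $\alpha$. In other words, the lift of $\delta$ never backtracks in the tree dual to the lifts of $\alpha$. The same is true for $\beta$, and so
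$$i(\delta,\alpha)=|b|,\qquad i(\delta,\beta)=|a|.$$
By Lemma \ref{smooth}, $\delta$ has a smoothing $C\subset Y$ with $i(C,\alpha)\geq |b|>0$. It meets $\alpha$ and $\beta$ in the same points as $\delta$.

Some component of $C$ intersects $\alpha$ essentially, so it is a non-peripheral curve in $Y$. The length of $C$ can be made arbitrarily close to that of $a\cup b$. This proves (1).

If $|b|\leq m$, then every essential component $\gamma$ of $C$ has $i(\gamma,\alpha)\leq m$. By Theorem \ref{detect}, with the roles of $\alpha$ and $\beta$ exchanged, $i(\gamma,\beta)\geq i(\gamma,\alpha)$. Summing over the components we get
$$|a|\geq i(C,\beta)\geq i(C,\alpha)\geq |b|.$$
Now (2) follows by symmetry.
\end{proof}

Let $z=\Lambda/s\geq 2$. We count the points of $Q$ in two ways.

First, cut each of $\alpha$ and $\beta$ into $L=\lfloor z\rfloor+1\leq 3z/2$ half-open arcs of equal length. Two points of $Q$ lying in the same arc of $\alpha$ and in the same arc of $\beta$ would give a circuit of length at most $\Lambda/L<s$. By Lemma \ref{circuit}(1) this cannot happen. So $|Q|\leq L^2$ and
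\begin{equation}\label{e-first}
n\leq 9z^2/2.
\end{equation}

Second, number the crossings $1,\dots,n$ along $\alpha$, and again along $\beta$. Each crossing then has two coordinates $(x,y)\in\{1,\dots,n\}^2$. Divide $\{1,\dots,n\}$ into
$$D=\lceil n/M\rceil\leq 2n/M$$
intervals of at most $M$ consecutive integers. This divides the square into $D^2$ boxes. Two points of $Q$ in the same box are joined by a circuit with $|a|=|x-x'|\leq m$ and $|b|=|y-y'|\leq m$. By Lemma \ref{circuit}(2),
$$|x-x'|=|y-y'|.$$
For three points of $Q$ in one box, with $x<x'<x''$, this gives $|y''-y|=|y''-y'|+|y'-y|$. Thus $y$ is a monotone function of $x$ on the points of $Q$ in any box.

In each box, order the points of $Q$ by $x$ and take the circuits joining consecutive points. Altogether we obtain at least $|Q|-D^2$ circuits. By monotonicity, within one box both their arcs on $\alpha$ and their arcs on $\beta$ have disjoint interiors. These arcs lie in the parts of $\alpha$ and of $\beta$ spanned by the two sides of the box. Each interval occurs as the first side of $D$ boxes and as the second side of $D$ boxes, so the total length of all these circuits is at most $D\Lambda$. By Lemma \ref{circuit}(1),
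$$n/2-D^2\leq Dz.$$
Using $D\leq 2n/M$, dividing by $n$ and applying (\ref{e-first}), we obtain
$$\frac12\leq\frac{4n}{M^2}+\frac{2z}{M}\leq 18\Big(\frac zM\Big)^2+2\,\frac zM.$$
The right side is at most $4/9$ when $z/M\leq 1/9$. Therefore
$$z>\frac M9\geq\frac{r-1}{108}>\frac r{110}.$$
Since $\Lambda$ can be taken arbitrarily close to $\ell(\alpha)+\ell(\beta)$, the proof is complete. \qed

\section{Proof of Theorem \ref{main-twist}}\label{s-twist}

Let $\phi\in\ker\rho$ and $\lambda(\phi)<(r/220)^2$. Since $\lambda(\phi)\geq 1$, we have $r>220$.

\begin{lemma}\label{fixes}
$\phi$ fixes every curve of some pants decomposition.
\end{lemma}

\begin{proof}
By (\ref{e-kernel}) and Corollary \ref{gap}, $\phi$ fixes every curve which is disjoint from its own image. Let $\Gamma$ be a maximal, possibly empty, family of disjoint non-isotopic curves fixed by $\phi$. Suppose that a component $Y$ of $F-\Gamma$ is not a pair of pants. By maximality, $\phi$ fixes no non-peripheral curve in $Y$. Hence no such curve is disjoint from its image. This implies that $\phi$ preserves $Y$ and that $\phi|_Y$ is irreducible. By the Nielsen-Thurston classification, \cite{Th,FM}, $\phi|_Y$ is periodic or pseudo-Anosov, and its dilatation $\theta$ is at most $\lambda(\phi)$. This contradicts Proposition \ref{piece}.
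\end{proof}

Let $P=\{\gamma_j\}$ be such a decomposition. If $\phi$ moves one of its pairs of pants to another one, then these two have the same three boundary curves. In that case $g=2$ and $\iota$ exchanges them as well. Since $\iota\in\ker\rho$, we can replace $\phi$ by $\iota\phi$ and assume that every pair of pants is preserved.

Then $\phi$ can exchange the two sides of $\gamma_j$ only if both lie in the same pair of pants, which closes up to a one-holed torus $S$. Let $h_S$ be the half twist of $S$, that is, its elliptic involution normalized so that $h_S^2=T_{\p S}$. It preserves all curves of $P$ and exchanges the sides of $\gamma_j$. A class which preserves each side of each curve of $P$ is a product of twists along these curves. Consequently,
$$\phi=\prod_j T_{\gamma_j}^{n_j}\cdot\prod_{S\in\mathcal S}h_S$$
for some set $\mathcal S$ of one-holed tori. Two tori $S,S'$ share their boundary only if $g=2$, and then $h_Sh_{S'}=\iota\,T_{\p S}$. So, replacing $\phi$ by $\iota\phi$ if necessary, we can assume that the tori in $\mathcal S$ have distinct boundaries.

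All these factors extend over $H$. The class $h_S$ extends as the rotation of a solid handle by $\pi$. If $\p S$ has color $2l$, this rotation preserves the part of $u_c$ inside the handle and inserts a half twist into the $2l$ strands entering it. That creates $l(2l-1)$ crossings, and one full twist in the framing of each of the $l$ arcs which enter the handle and come back. By (F1), it multiplies $u_c$ by
$$\eta(2l)=A^{l(2l-1)}(-A^3)^l=(-1)^lA^{2l(l+1)},$$
cf. \cite{MV}. Likewise $T_{\gamma_j}$ multiplies $u_c$ by $\eta(c_j)^2$. (The opposite convention for the handedness of twists inverts all these numbers, which does not affect the argument.) Hence, by (F4), up to a scalar independent of $c$,
$$\rho(\phi)u_c=\prod_j\eta(c_j)^{N_j}\,u_c,$$
where $N_j=2n_j+1$ if $\gamma_j$ bounds a torus in $\mathcal S$, and $N_j=2n_j$ otherwise.

Fix $j$. Give $\gamma_j$ the color $2$, $4$ or $6$, and give all other curves the color $4$. These are three even colorings. Since $\rho(\phi)$ is scalar, the $N_j$-th powers of
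$$\eta(2)=-A^4,\qquad\eta(4)=A^{12},\qquad\eta(6)=-A^{24}$$
coincide. Thus $(-A^8)^{N_j}=(-A^{12})^{N_j}=1$, which implies that $A^{4N_j}=1$ and $(-1)^{N_j}=1$. As $K$ contains a root of unity of even order, its characteristic is not $2$. So every $N_j$ is even and $\mathcal S$ is empty. Finally, $A^{4N_j}=1$ means that $r$ divides $N_j=2n_j$. For $p$ odd we have $r=p$, and hence $p$ divides $n_j$. \qed

\end{document}
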